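\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\ls}{\lesssim}

\title[Grow-up rates in a bounded planar domain]{Grow-up rates and complete asymptotics for the critical Patlak--Keller--Segel model in a bounded planar domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the parabolic-elliptic Patlak--Keller--Segel system with critical mass $8\pi$ and a Dirichlet condition for the chemoattractant. For radial solutions in a disk, Kavallaris and Souplet found the leading behaviour of the growing density. We determine the rate and the profile of every unbounded solution in every smooth bounded planar domain, with no symmetry or smallness assumption. Exactly two regimes occur, and the domain alone decides between them. In the first, the maximal density grows like $\exp\sqrt{2\kappa t}$ and has an expansion to all orders, in which the initial data appear only through a time shift. In the second, which occurs in borderline domains, it grows like $t/\log t$.
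\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Patlak--Keller--Segel model}
Let $\Omega\subset\R^2$ be a bounded connected open set with $C^\infty$ boundary and outer normal $\nu$. Cells of density $\rho$, attracted by a rapidly diffusing chemical $c$ which they produce, are modelled by
\begin{equation}\label{PKS}
\begin{cases}
\rho_t=\nabla\cdot(\nabla\rho-\rho\nabla c),\qquad -\Delta c=\rho&\text{in }\Omega,\\
\partial_\nu\rho-\rho\,\partial_\nu c=0,\qquad c=0&\text{on }\partial\Omega,\\
\rho(\cdot,0)=\rho_0 .
\end{cases}
\end{equation}
In the theory of self-gravitating particles this is the Smoluchowski--Poisson system. The mass is conserved. Solutions of mass less than $8\pi$ stay bounded, while larger masses allow blow-up in finite time; see \cite{BN,S1}. This paper concerns the threshold:
\begin{equation}\label{data}
0\le\rho_0\in L^\infty(\Omega),\qquad \int_\Omega\rho_0=8\pi .
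\end{equation}

\subsection{Earlier work on the critical mass}
Radial solutions in the unit disk are global and converge to $8\pi\delta_0$ \cite{BKLN,OSS}. Kavallaris and Souplet \cite{KS} confirmed a formal prediction of Sire and Chavanis \cite{SC} by proving that
\begin{equation}\label{KSrate}
\rho(0,t)=8\exp\Bigl[\frac52+\sqrt{8t}\Bigr]\Bigl(1+O(t^{-1/2}\log t)\Bigr),
\end{equation}
together with an expansion of the cumulative mass. (Their time variable is our $4t$.) They use sub- and supersolutions for the cumulative mass, a tool which requires radial symmetry.

In general domains, Suzuki \cite{S2} showed that blow-up in infinite time produces Dirac masses of weight $8\pi$ with no remainder, which move by the gradient flow of the point vortex Hamiltonian. This gives no rate. The steady states of mass $8\pi$ are understood through the work of Caglioti, Lions, Marchioro and Pulvirenti \cite{CLMP}, Chang, Chen and Lin \cite{CCL}, and Bartolucci and Lin \cite{BL}. We know of no published grow-up rate for \eqref{PKS}--\eqref{data} outside the radial class, even in a disk.

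\medskip
\noindent{\bf Remark 1.1.} In the whole plane the second moment is conserved, and the density grows only like $\log t$. Such solutions were constructed in \cite{GhM,DDDMW}. Buseghin and Collot \cite{BC} recently proved that all critical solutions with finite second moment behave in this way. Our theorem is a counterpart of theirs for bounded domains, with different rates and a different proof.

\subsection{Heuristic description of the results and methods}
A concentrating solution resembles a bubble $8\eps(\eps+|x-q|^2)^{-2}$, whose second moment is about $8\pi\eps\log(1/\eps)$. Let $m(\eps)$ be the mass of the steady state of the same height. The excess $8\pi-m(\eps)$ makes the second moment decrease:
\[
\frac{d}{dt}\Bigl(2\pi\eps\log\frac1\eps\Bigr)\approx m(\eps)-8\pi=8D\eps+O(\eps^2).
\]
Here $D$ depends on the domain. If $D<0$, this gives $\log(1/\eps)\sim C\sqrt t$. If $D=0$, we prove that the coefficient of $\eps^2$ is always strictly negative. This gives $1/\eps\sim Ct/\log t$ and rules out any third regime.

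To make this rigorous we use moments adapted to the linear equation which holds away from the bubble. Their positivity shows that the concentration scale varies slowly. The free energy then controls the shape of the bubble. The maximum principle is used only in the outer region, for a linear equation.

Section 2 states the results. Section 3 collects estimates for densities of bounded energy, the moment identity, and the expansion of the steady states. The proofs are completed in Section 4.

\section{Main results}

Let $G(x,y)=-\frac1{2\pi}\log|x-y|+H(x,y)$ be the Dirichlet Green function, and $\gamma(x)=H(x,x)$ the Robin function. For $a\in\Omega$ put
\[
\cL_a=\Delta+8\pi\nabla G(\cdot,a)\cdot\nabla,\qquad
k_a(x)=8\pi\bigl(H(x,a)-\gamma(a)\bigr)-4\pi\nabla\gamma(a)\cdot(x-a).
\]
The function $k_a$ is harmonic and vanishes to second order at $a$. For a critical point $p$ of $\gamma$, set
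\[
W=\frac{e^{k_p}}{|x-p|^4},\qquad D(p)=\lim_{r\to0}\Bigl(\int_{\Omega\setminus B(p,r)}W-\frac{\pi}{r^2}\Bigr).
\]
Then $\cL_p=W^{-1}\nabla\cdot(W\nabla)$. Let $\varphi_0=1$ and define $\varphi_j\in C(\overline\Omega)$ by
\begin{equation}\label{phij}
-\cL_p\varphi_{j+1}=\varphi_j\ \text{ in }\Omega\setminus\{p\},\qquad \partial_\nu\varphi_{j+1}=0\ \text{ on }\partial\Omega,\qquad\varphi_{j+1}(p)=0
\end{equation}
(see Lemma \ref{Lop}).

The domain is \emph{of first kind} if it carries no steady state of mass $8\pi$. By \cite{BL}, this holds exactly when $D(q)\le0$ at some critical point $q$, which is then the unique maximum point of $\gamma$. In this case we take $p=q$ and define
\begin{gather*}
b_0=\lim_{r\to0}\Bigl(\int_{\Omega\setminus B(q,r)}W\varphi_1+\frac\pi2\log r\Bigr),\qquad b_j=\int_\Omega W\varphi_1\varphi_j\quad(j\ge1),\\
\kappa=-\frac4\pi D(q),\qquad \alpha=2-\frac4\pi b_0,\qquad\beta=\frac4\pi\kappa b_1,\qquad
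R_\eps(x)=\frac{8\eps\, e^{k_q(x)}}{(\eps+|x-q|^2)^2}.
\end{gather*}

\begin{thm}\label{main}
Let $\rho$ be any unbounded solution of \eqref{PKS}--\eqref{data}, and set $A(t)=\frac18\|\rho(t)\|_\infty$. Then $\rho$ is global, $\Omega$ is of first kind, and the following hold as $t\to\infty$.

\smallskip
\noindent{\rm(i)} Suppose $D(q)<0$. There are numbers $\beta_1,\beta_2,\dots$ depending only on $\Omega$, and a number $t_0$ depending on the solution, such that for every $N\ge0$
\begin{equation}\label{full}
\frac12(\log A-\alpha)^2+\beta\log\log A+\sum_{n=1}^N\frac{\beta_n}{(\log A)^n}=\kappa(t-t_0)+O\bigl(t^{-(N+1)/2}\bigr).
\end{equation}
In particular,
\begin{equation}\label{rate1}
A(t)=\exp\Bigl[\alpha+\sqrt{2\kappa t}-\frac{\beta\log(2\kappa t)+2\kappa t_0}{2\sqrt{2\kappa t}}+O\Bigl(\frac1t\Bigr)\Bigr].
\end{equation}
Moreover, uniformly in $\overline\Omega$,
\begin{equation}\label{prof1}
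\rho(x,t)=R_{1/A(t)}(x)\Bigl(1+\frac{\kappa\,\varphi_1(x)}{\log A(t)}+O\Bigl(\frac1t\Bigr)\Bigr).
\end{equation}

\noindent{\rm(ii)} Suppose $D(q)=0$. There are $\kappa_*>0$, depending only on $\Omega$, and $\delta>0$ such that
\begin{equation}\label{rate2}
A\,(\log A-\alpha-1)=\kappa_*t+O(t^{1-\delta}),\qquad\text{so that}\qquad A(t)\sim\frac{\kappa_*t}{\log t}.
\end{equation}
Moreover $\rho(\cdot,t)=R_{1/A(t)}\bigl(1+O(t^{-\delta})\bigr)$ uniformly in $\overline\Omega$.
\end{thm}

The constant $\kappa_*$ is defined in Lemma \ref{branch}. In a domain of first kind every solution of mass $8\pi$ is unbounded (Lemma \ref{conc}), so the theorem applies there to all data \eqref{data}.

\begin{cor}\label{disk}
Let $\Omega$ be the unit disk and let $\rho_0$, radial or not, satisfy \eqref{data}. Then, for a constant $C_0=C_0(\rho_0)$ and uniformly in $x$,
\begin{gather*}
\rho(x,t)=\frac{8A(t)}{(1+A(t)|x|^2)^2}\Bigl(1+\frac{2|x|^2-|x|^4}{2\log A(t)}+O\Bigl(\frac1t\Bigr)\Bigr),\\
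A(t)=\exp\Bigl[\frac52+\sqrt{8t}-\frac{7\log t+C_0}{24\sqrt{8t}}+O\Bigl(\frac1t\Bigr)\Bigr].
\end{gather*}
\end{cor}

\noindent{\bf Remarks 2.1.} (a) The solutions of \cite{KS} have bounded density at positive times. The corollary therefore contains \eqref{KSrate} and, after integration over annuli, their expansion of the cumulative mass. It also shows that the error in \eqref{KSrate} has exactly the stated order. The barriers of \cite{KS} use the equation $a'=\frac{a}{\log a}(1+\frac5{2\log a}+\frac K{\log^2a})$, with $K<21/4$ and $K>23/4$ respectively. Our expansion corresponds to $K=17/3$.

(b) The constant $t_0$ cannot be removed, since the system is autonomous.

(c) Case (ii) occurs. For the ellipses $x_1^2/l^2+x_2^2<1$, the number $D(0)$ is continuous in $l\ge1$ and equals $-\pi$ at $l=1$. Comparison with the disk and the strip bounds $H(\cdot,0)$ near $0$, uniformly in $l$. Since $W\ge e^{-8\pi\gamma(0)}$, it follows that $D(0)\to\infty$ as $l\to\infty$. So $D(0)=0$ for some $l$.

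(d) Grow-up with several bubbles, at masses $16\pi,24\pi,\dots$, is not treated here.

\section{Preliminaries}

We write $f\ls g$ for $f\le Cg$, and $f\asymp g$ for $f\ls g\ls f$. Unmarked integrals and norms are over $\Omega$, and densities are extended by zero. A kernel and its integral operator have the same name; thus $c=G\rho$.

\subsection{Local existence and steady states}
Problem \eqref{PKS} has a unique maximal solution. It is smooth and positive on $\overline\Omega$ for $t>0$, and it continues as long as it is bounded \cite{BN,S1}. After a time shift we assume that it is smooth and positive at $t=0$. With $\mu=\log\rho-G\rho$, set
\[
F(\rho)=\int\rho\log\rho-\frac12\int\rho\,G\rho,\qquad I(\rho)=\int\rho|\nabla\mu|^2 .
\]
Along a solution,
\begin{equation}\label{diss}
F'=-I,\qquad \Bigl|\frac d{dt}\int\rho\psi\Bigr|=\Bigl|\int\rho\nabla\mu\cdot\nabla\psi\Bigr|\ls\|\nabla\psi\|_\infty\sqrt I .
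\end{equation}
Steady states are the positive densities with constant $\mu$. We use the following known facts about them.

\begin{prop}\label{known}
{\rm(a)} There is at most one steady state of mass $8\pi$ {\rm\cite{CCL,BL}}.

{\rm(b)} If $D(q)\le0$ at a critical point $q$ of $\gamma$, then $q$ is the unique maximum point, it is nondegenerate, and $\Omega$ is of first kind {\rm\cite[Theorem 1.1, Corollary 1.2]{BL}}. In this case there are steady states $S_n\rightharpoonup8\pi\delta_q$, of masses less than $8\pi$, with $GS_n\to8\pi G(\cdot,q)$ locally uniformly in $\overline\Omega\setminus\{q\}$ {\rm\cite{CLMP,NS,BL}}.

{\rm(c) (Bol's inequality \cite{BL}.)} If $S$ is a steady state of mass at most $8\pi$ and $O\Subset\Omega$ is smooth and open, then $2(\int_{\partial O}\sqrt S)^2\ge(\int_OS)(8\pi-\int_OS)$.
\end{prop}

In (c), disconnected sets follow from connected ones by summation.

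\subsection{Densities of bounded free energy}
For $\lambda>0$ and $\xi\in\R^2$ put
\[
d=\sqrt{\lambda^2+|x-\xi|^2},\qquad U=U_{\lambda,\xi}=\frac{8\lambda^2}{d^4},\qquad Z=Z_{\lambda,\xi}=\frac{\bigl(2\lambda(x-\xi),\,|x-\xi|^2-\lambda^2\bigr)}{d^2}.
\]
The map $Z:\R^2\to\mathbb S^2$ is conformal, with area element $\frac12U\,dx$. It pulls back the Green function of the sphere to
\[
\Gamma(x,y)=-\frac1{2\pi}\log\frac{\lambda|x-y|}{d(x)d(y)}\ge0 .
\]
Hence $\|\Gamma\eta\|_{L^2(U)}\ls\|\eta\|_{L^1}$, and $\eta\mapsto U\Gamma\eta$ is compact on $L^1(\R^2)$.

Each nonzero integrable density $\rho$ has a unique \emph{conformal barycentre} $(\lambda,\xi)$, defined by $\int_{\R^2}\rho Z=0$, and it depends continuously on $\rho$ \cite{DE}. If $\rho$ is supported in $\overline\Omega$, the barycentre maximizes $\int\rho\log U_{\lambda,\xi}$, and it satisfies $\lambda+|\xi|\ls1$.

In the next two lemmas, $\rho$ is smooth and positive on $\overline\Omega$, has mass $8\pi$ and barycentre $(\lambda,\xi)$, and satisfies $F(\rho)\le F_0$. Constants depend on $\Omega$ and $F_0$. Let $\cN(x,y)=-\frac1{2\pi}\log|x-y|$ and $F_*=\int_{\R^2}(U\log U-\frac12U\cN U)$, which is independent of $(\lambda,\xi)$. Put
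\[
\cE=F(\rho)+\frac12\int\rho\,H\rho-F_*,\qquad\cH=\int\rho\log\frac\rho U .
\]

\begin{lem}\label{energy}
We have $0\le\cE\le\cH\le3\cE\ls1$, and
\begin{gather}
\int\rho\log\frac d\lambda\ls1,\qquad\int_{B(x,\theta d(x))}\rho\ls\frac1{|\log\theta|}\quad(x\in\R^2,\ 0<\theta<1),\label{ui}\\
|H\rho|\ls1,\qquad e^{G\rho}\asymp d^{-4}\quad\text{in }\Omega.\label{pot}
\end{gather}
If $\lambda$ is small, then $\xi$ lies in a fixed compact set $\cK\subset\Omega$.
\end{lem}

\begin{proof}
The first assertion follows by duality, in the spirit of Carlen \cite{Ca}. For any bubble $\tilde U$, let $w=\cN(\rho-\tilde U)+\text{const}$, with $\int_{\R^2}\tilde Uw=0$. Since $\log\tilde U-\cN\tilde U$ is constant,
\[
\cE=\tilde\cH-\frac12\int_{\R^2}|\nabla w|^2,\qquad\text{where }\tilde\cH=\int\rho\log(\rho/\tilde U).
\]
Thus $\cE\le\cH$. Now choose $\tilde U$ at the barycentre of $e^{\cN\rho}$, so that $\int_{\R^2}\tilde Ue^w\tilde Z=0$. Under this constraint, the theorem of Gui and Moradifam \cite{GM} states that
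\[
\log\Bigl(\frac1{8\pi}\int_{\R^2}\tilde Ue^w\Bigr)\le\frac1{32\pi}\int_{\R^2}|\nabla w|^2 .
\]
Jensen's inequality and the identity $\int\rho w=\int_{\R^2}|\nabla w|^2$ then give $\tilde\cH\ge\frac34\int_{\R^2}|\nabla w|^2$. Hence $0\le\cH\le\tilde\cH\le3\cE$. As $H$ is bounded above, both $\cE$ and $|\int\rho H\rho|$ are bounded.

Young's inequality gives $0\le\Gamma\rho(x)\le\cH+\int_{\R^2}Ue^{\Gamma(x,\cdot)}\ls1$, also for $x=\infty$. This yields \eqref{ui}, because $2\pi\Gamma(\infty,\cdot)=\log(d/\lambda)$ and $2\pi\Gamma(x,\cdot)\ge|\log\theta|$ on $B(x,\theta d(x))$. Also,
\begin{equation}\label{NG}
\cN\rho+4\log d=\Gamma\rho-\Gamma\rho(\infty)=O(1).
\end{equation}
If $\lambda_n\to0$ and $\xi_n\to p$, then $\rho_n\rightharpoonup8\pi\delta_p$ by \eqref{ui}. The point $p$ is not on $\partial\Omega$, since otherwise $H(x,y)\to-\infty$ as $x,y\to p$. This gives $\cK$, and shows that $d\asymp1$ on $\partial\Omega$. So the harmonic function $H\rho$, equal to $-\cN\rho$ on $\partial\Omega$, is bounded. With \eqref{NG} we obtain \eqref{pot}.
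\end{proof}

We enlarge $\cK$ to contain all critical points of $\gamma$. We fix $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$ and $\chi=1$ near $\cK$.

\begin{lem}\label{hardy}
There is a positive multiple $\sigma$ of $e^{G\rho}$ such that $\sigma\ls U$ and $\phi=\sqrt\rho-\sqrt\sigma$ satisfies
\begin{equation}\label{H1}
\int\frac{\phi^2}{d^2}+\|\phi\|_4^2\ls I .
\end{equation}
If $\lambda$ is small and $I\ls1/\lambda$, then
\begin{equation}\label{H2}
\lambda^2|\log\lambda|\ls\int d^2\rho,\qquad\|\rho-\sigma\|_1^2\ls I\int d^2\rho .
\end{equation}
Along any sequence with $\lambda\to0$ and $\|\rho-\sigma\|_1\to0$, we have $\|\sigma-U\|_1\to0$.
\end{lem}

\begin{proof}
Let $f=(\rho e^{-G\rho})^{1/2}$, so that $I\asymp\int d^{-4}|\nabla f|^2$. We claim that
\begin{equation}\label{HP}
\int d^{-6}(f-\bar f)^2\ls\int d^{-4}|\nabla f|^2
\end{equation}
for a constant $0<\bar f\ls\lambda$. For $\lambda$ bounded below this is Poincar\'e's inequality. For small $\lambda$, let $\bar f$ be the mean of $f$ on $B(\xi,2\lambda)$; Poincar\'e's inequality handles that ball. Multiply the identity
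\[
-\nabla\cdot\bigl((x-\xi)d^{-6}\bigr)=(4-6\lambda^2d^{-2})\,d^{-6}
\]
by $(f-\bar f)^2$ and integrate over a ball $B(\xi,r_0)\subset\Omega$ of fixed radius. The boundary term has the favourable sign, so Cauchy--Schwarz gives the bound on this ball. Poincar\'e's inequality in $\Omega$ gives the rest.

Take $\sigma=\bar f^2e^{G\rho}$. Then $|\phi|\asymp d^{-2}|f-\bar f|$, and $\|d^{-2}(f-\bar f)\|_{H^1}^2\ls I$ by \eqref{HP}. This proves \eqref{H1}.

Let $I\ls1/\lambda$. For a large fixed $K$, the ball $B(\xi,K\lambda)$ contains half the mass of $\rho$, while the integral of $\phi^2$ over it is $O(\lambda)$. Hence $\sigma\asymp U$. Since $\int_{d<\lambda^{3/4}}d^2\phi^2\ls\lambda^3I\ls\lambda^2$, the first part of \eqref{H2} follows. The second is then Cauchy--Schwarz.

For the last assertion, rescale so that $(\lambda,\xi)=(1,0)$. By \eqref{NG}, $\sigma/U$ is a bounded multiple of $\exp(\Gamma\rho+H\rho-H\rho(\xi))$. Here $H\rho-H\rho(\xi)\to0$ locally uniformly, and $\Gamma\rho$ is bounded and precompact in $L^1(U)$. So a subsequence of $\sigma$ converges in $L^1(\R^2)$ to a solution of $-\Delta\log\sigma=\sigma$ with mass $8\pi$ and barycentre $(1,0)$. All such solutions are bubbles \cite{CL}, so the limit is $U$.
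\end{proof}

\begin{lem}\label{stab}
Let $\xi\in\cK$ and $U=U_{\lambda,\xi}$. For $i=1,2$, let $\rho_i\in L^\infty(\Omega)$, and let $\sigma_i\ls U$ be a positive multiple of $e^{G\rho_i}$. If $\lambda$ and $\|\sigma_i-U\|_1$ are small enough, then $\eta=\rho_1-\rho_2$ and $w=\log(\sigma_1/\sigma_2)$ satisfy
\[
\|\eta\|_1+\|w\|_{L^2(U)}\ls e:=\|\rho_1-\sigma_1\|_1+\|\rho_2-\sigma_2\|_1+\Bigl|\int\eta\Bigr|+\Bigl|\int\eta Z\Bigr| .
\]
\end{lem}

\begin{proof}
Write $w=\Gamma\eta+w_0+w_1$, where $w_0$ is constant and
\[
w_1=H\eta-H\eta(\xi)-\frac1{2\pi}\Bigl(\int\eta\Bigr)\log\frac d\lambda,\qquad\|w_1\|_{L^2(U)}\le Ce+o(1)\|\eta\|_1 .
\]
We have $\sigma_1-\sigma_2=\bar\sigma w$ with $\bar\sigma$ between $\sigma_1$ and $\sigma_2$, and $\int(\bar\sigma-U)^2/U=o(1)$. Therefore
\[
\|\eta-U(\Gamma\eta+w_0)\|_{L^1(\R^2)}\le Ce+o(1)\bigl(\|\eta\|_1+|w_0|\bigr).
\]
It remains to see that the scale-invariant map
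\[
(\eta,w_0)\mapsto\Bigl(\eta-U(\Gamma\eta+w_0),\ \int_{\R^2}\eta,\ \int_{\R^2}\eta Z\Bigr)
\]
is bounded below on $L^1(\R^2)\times\R$. As $U\Gamma$ is compact, injectivity suffices. On the kernel, $\eta/U$ solves $-\Delta_{\mathbb S^2}f=2f$. So it is a linear combination of the components of $Z$, and it vanishes by the last condition.
\end{proof}

\subsection{Local regularity}
Let $\rho$ now solve \eqref{PKS}--\eqref{data}, and let $d(x,t)$ correspond to the barycentre of $\rho(t)$. For $x_0\in\overline\Omega$, write $B_r=B(x_0,r)\cap\Omega$ and $Q_r=B_r\times[t_1-r^2,t_1]$.

\begin{lem}\label{reg}
There are $r_0,\vartheta>0$ such that, if $r\le\min(r_0,\sqrt{t_1})$ and $d(x_0,t)\ge2r$ on $[t_1-r^2,t_1]$, then
\[
\sup_{B_{r/8}}\rho(t_1)+r^\vartheta[\rho(t_1)]_{C^\vartheta(B_{r/8})}\ls r^{-2}\sup_{t_1-r^2\le t\le t_1}\int_{B_r}\rho(t).
\]
\end{lem}

\begin{proof}
Once we know that $|\nabla c|\ls1/r$ in $Q_{r/4}$, this is the De Giorgi--Nash--Moser estimate for linear equations with a conormal boundary condition \cite[Chapter VI]{Li}. By \eqref{pot}, $c(t)$ has bounded oscillation in $B_r$. By the gradient estimate for Poisson's equation, it is thus enough to prove $\rho\ls r^{-2}$ in $Q_{r/2}$.

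Let $s$ maximize $(r-s)^2\sup_{Q_s}\rho$, and write $\sup_{Q_s}\rho=\rho(x_2,t_2)=l^{-2}$. Suppose $l\le(r-s)/4$. Then $\rho\le4l^{-2}$ in the cylinder of radius $2l$ at $(x_2,t_2)$, so $|\nabla c|\ls1/l$ in that of radius $l$. The linear estimate gives $\int_{B(x_2,l)}\rho\gtrsim1$ at some time in this cylinder. Then $l\gtrsim r$ by \eqref{ui}. In all cases $(r-s)/l\ls1$, as required.
\end{proof}

\subsection{The operator $\cL$ and a moment identity}
In the next lemma $p$ is a critical point of $\gamma$ and $r=|x-p|$. The constants are uniform in $p$. We write $\psi=O_2(r^s)$ if $|\nabla^j\psi|\ls r^{s-j}$ for $j\le2$.

\begin{lem}\label{Lop}
The problems \eqref{phij} have unique solutions. They satisfy $\varphi_j=O_2(r^2)$ for $j\ge1$, and
\[
\varphi_1=\tfrac14\chi r^2(1+k_p)+\varphi^\sharp\asymp r^2,\qquad\varphi^\sharp=O_2(r^4).
\]
The mean of $\varphi_1$ on $\partial B(p,r)$ satisfies
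\begin{equation}\label{mean}
\bar\varphi_1'(r)=\frac r2+\frac{D(p)}{2\pi}r^3+O(r^5).
\end{equation}
There is also a function $\varphi^\flat=O_2(r^4)$ with $-\cL_p\varphi^\flat=r^3$, $\partial_\nu\varphi^\flat=0$ and $\varphi^\flat\asymp r^4$.
\end{lem}

\begin{proof}
Consider the problem $-\cL_p\psi=f$, $\partial_\nu\psi=0$, $\psi(p)=0$, where $|f|+r|\nabla f|\ls r^{s-2}$ and $s\in\{2,3,5\}$. Uniqueness follows from the maximum principle. We have $\cL_pr^s=s(s-4)r^{s-2}+O(r^s)$. So large multiples of $r^2$, $r^3$ and $r^4-r^5$ are supersolutions in a small ball $B$, in the three cases respectively. Extend them continuously by solving $-\cL_p\psi=\|f\|_\infty$ in $\Omega\setminus B$, with $\partial_\nu\psi=0$ on $\partial\Omega$. If the multiple is large, the radial derivative jumps down across $\partial B$, and we have a global supersolution. Exhaustion of $\Omega\setminus\{p\}$ and rescaled Schauder estimates give a solution $\psi=O_2(r^{\min(s,4)})$.

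This constructs the $\varphi_j$ and $\varphi^\flat$. They are positive away from $p$, and the local subsolution $r^4+r^5$ gives $\varphi^\flat\gtrsim r^4$.

For any harmonic function $k(y)$ one computes
\begin{equation}\label{alg}
\Bigl(\Delta-\frac{4y\cdot\nabla}{|y|^2}+\nabla k\cdot\nabla\Bigr)\bigl(|y|^2(1+k)\bigr)=-4-4k+2(1+k)\,y\cdot\nabla k+|y|^2|\nabla k|^2 .
\end{equation}
If $k=O(|y|^2)$, the right side is $-4+O(|y|^3)$. So the case $s=5$ gives $\varphi^\sharp$.

Finally, the circular mean of $e^{k_p}$ is $1+O(r^4)$. Hence \eqref{mean} follows from
\[
\int_{\partial B(p,r)}W\partial_r\varphi_1=\int_{\Omega\setminus B(p,r)}W=\frac\pi{r^2}+D(p)+O(r^2).\qedhere
\]
\end{proof}

For $\psi\in C^2(\overline\Omega)$ with $\partial_\nu\psi=0$, we use the symmetrization of Senba and Suzuki \cite{SS,S1}:
\[
\frac d{dt}\int\rho\psi=\cA_\psi(\rho),\qquad\cA_\psi(f):=\int f\Delta\psi+\frac12\iint K_\psi(x,y)f(x)f(y),
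\]
where $K_\psi=\nabla\psi(x)\cdot\nabla_xG+\nabla\psi(y)\cdot\nabla_yG$. One has $|K_\psi|\ls\|\psi\|_{C^2}$. Near the boundary this is seen by flattening it conformally: then $G=\frac1{4\pi}\log(1+4x_2y_2|x-y|^{-2})$ up to a smooth term, and the normal component of $\nabla\psi$ is $O(x_2)$. For smooth $f>0$ we also have $\cA_\psi(f)=-\int f\nabla(\log f-Gf)\cdot\nabla\psi$.

\begin{lem}\label{moment}
Let $a$ be near $\cK$ and $r=|x-a|$. Assume in addition that $\psi=\theta r^2+\psi_4$, where $|\theta|\le C_\psi$ and $|\nabla^j\psi_4|\le C_\psi r^{4-j}$ for $j\le2$. There is a quadratic form $\cQ_\psi$ such that, for bounded $f,g\ge0$ and $m=\int f$,
\begin{gather}
\cA_\psi(f)=\int f(\cL_a\psi+4\theta)+\cQ_\psi(f)+(8\pi-m)\Bigl(\frac{\theta m}{2\pi}+O\Bigl(C_\psi\int rf\Bigr)\Bigr),\label{mom}\\
|\cQ_\psi(f)-\cQ_\psi(g)|\ls C_\psi\int r|f-g|\int r(f+g).\label{Qlip}
\end{gather}
If $C_\psi\ls1$ and the circular means of $\psi$ about $a$ satisfy \eqref{mean}, then
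\begin{equation}\label{QU}
\cQ_\psi(U_{\lambda,a})=8D(p)\lambda^2+O(\lambda^3).
\end{equation}
\end{lem}

\begin{proof}
Take $a=0$. Let $\cQ_\psi(f)=\frac12\iint\tilde Kff$, where
\[
\tilde K(x,y)=K_\psi(x,y)-K_\psi(x,0)-K_\psi(0,y)-\theta/\pi .
\]
Since $K_\psi(x,0)=\nabla\psi\cdot\nabla G(x,0)=-\theta/\pi+O(C_\psi r)$, expanding gives \eqref{mom}.

For \eqref{Qlip} we show that $|\tilde K|\ls C_\psi|x||y|$. This is clear unless both points are near $0$. There the contribution of $H$ is $\nabla\psi(x)\cdot(\nabla_xH(x,y)-\nabla_xH(x,0))$ plus the symmetric term, which obeys the bound. In the logarithmic part, the contribution of $\theta r^2$ cancels. There remains the double difference of
\[
K_4(x,y)=-\frac{(\nabla\psi_4(x)-\nabla\psi_4(y))\cdot(x-y)}{2\pi|x-y|^2}.
\]
It obeys the bound because $|K_4|\ls C_\psi(|x|^2+|y|^2)$, and $|K_4(x,y)-K_4(x,0)|\ls C_\psi|x||y|$ for $|y|\le|x|/2$.

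Let $U=U_{\lambda,0}$, restricted to $\Omega$. The function $GU-8\pi G(\cdot,0)+4\log(d/r)$ is harmonic, and its boundary values show that it is $O(\lambda^2)$ in $C^1$. Apply \eqref{mom} with $\theta=\frac14$ and $8\pi-m=O(\lambda^2)$:
\[
\cQ_\psi(U)+8\pi=\int U\nabla\psi\cdot\nabla\bigl(GU-8\pi G(\cdot,0)\bigr)+O(\lambda^3)=\int\frac{32\lambda^4}{d^6}\,\frac{\partial_r\psi}r+O(\lambda^3).
\]
Now use \eqref{mean} and $\int_{\R^2}\lambda^4d^{-6}=\int_{\R^2}\lambda^2r^2d^{-6}=\pi/2$.
\end{proof}

\subsection{Steady states in a borderline domain}
The next lemma is needed only for Theorem \ref{main}(ii). The role of $D$ as the first-order coefficient of the mass is known from \cite{CCL,BL}. The point here is the strict sign at second order.

\begin{lem}\label{branch}
Let $D(q)=0$. For small $h>0$ there is a smooth family of steady states with $S_h=R_h(1+O(\sqrt h))$ uniformly in $\Omega$. Their mass is smooth up to $h=0$, and
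\[
m(h)=8\pi-2\pi\kappa_*h^2+O(h^3)\qquad\text{with }\kappa_*>0 .
\]
\end{lem}

\begin{proof}
\emph{Step 1.} {\bf Construction.} Let $q=0$, identify $\R^2$ with $\mathbb C$, and fix a small disk $B$ centred at $0$. Extend a small function $\eta\in C^{2,1/2}(\partial B)$ harmonically to $B$. Since $q$ is nondegenerate, there is a unique small $p=p(\eta)$ such that
\[
\hat k=8\pi\bigl(H(\cdot,p)-\gamma(0)\bigr)+\eta
\]
satisfies $\nabla\hat k(p)=4\pi\nabla\gamma(p)+\nabla\eta(p)=0$. Let $\mathfrak k$ be holomorphic, real at $p$, with real part $\hat k$. Then $-(z-p)^{-2}e^{\mathfrak k/2}$ has no residue. So it has a primitive
\[
g=\frac{e^{\hat k(p)/2}}{z-p}\bigl(1+O(|z-p|^2)\bigr).
\]
By Liouville's formula, $u=\log\bigl(|g'|^2(1+h|g|^2)^{-2}\bigr)$ solves $-\Delta u=8he^u$ in $B$ for $h>0$.

Solve the same equation in $\Omega\setminus B$ by perturbation from $h=0$, with the same values on $\partial B$ and with $u=-8\pi\gamma(0)$ on $\partial\Omega$. The jump of the normal derivative across $\partial B$ is a smooth function of $(\eta,h)$ near $(0,0)$, with values in $C^{1,1/2}(\partial B)$. At $h=0$ it is the sum of the inner and outer Dirichlet-to-Neumann maps applied to $\eta$, and this sum is an isomorphism. The implicit function theorem gives a smooth curve $\eta(h)$, with $\eta(0)=0$, on which the jump vanishes.

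Call the resulting functions $u_h,g_h$, and set $S_h=8he^{u_h}$. As $\eta$ and $p$ are $O(h)$, we have $S_h=R_h(1+O(\sqrt h))$. The mass $m(h)=-\int_{\partial\Omega}\partial_\nu u_h$ is smooth.

\emph{Step 2.} {\bf Expansion of the mass.} Let $B'\ni0$ be a small smooth Jordan domain and $K_h=\mathbb C\setminus g_h(B')$. A change of variables gives
\begin{equation}\label{mass}
\frac{m(h)-8\pi}{8h}=\int_{\Omega\setminus B'}e^{u_h}-\int_{K_h}\frac{d\zeta}{(1+h|\zeta|^2)^2}.
\end{equation}
Here $e^{u_0}=W$ and $g_0=1/z+O(z)$, so $|K_0|=\pi r^{-2}+O(r^2)$ when $B'=B(0,r)$. Hence $m'(0)=8D(q)=0$, and
\begin{equation}\label{area}
\int_{\Omega\setminus B'}W=|K_0|\qquad\text{for every such }B'.
\end{equation}
Let a dot denote $\partial_h$ at $h=0$. Then
\[
-\Delta\dot u=8W\ \text{ in }\Omega\setminus\{0\},\qquad\dot u=0\ \text{ on }\partial\Omega,\qquad\int_{\partial\Omega}\partial_\nu\dot u=0 .
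\]
In the coordinate $\zeta=g_0(z)$ we have a Laurent expansion $\dot g=a_2\zeta^2+a_1\zeta+O(1)$ at infinity. Therefore
\[
\dot u=2\operatorname{Re}\frac{d\dot g}{d\zeta}-2|\zeta|^2=P(\zeta)+O(|\zeta|^{-2}),
\]
where $P=2\operatorname{Re}(2a_2\zeta+a_1)-2|\zeta|^2=s_0-2|\zeta-\zeta_0|^2$ for some $s_0$ and $\zeta_0$.

Choose $B'$ so that $K_0$ is the disk $\{P\ge s\}$, with $s$ very negative. The derivative of $|K_h|$ is the flux of $\dot g$ through $\partial K_0$, which equals $\int_{K_0}2\operatorname{Re}(2a_2\zeta+a_1)$. Differentiating \eqref{mass} and using \eqref{area}, we obtain
\begin{equation}\label{kap}
-\frac\pi4\kappa_*=\int_{\Omega\setminus B'}W(\dot u-s)-\int_{K_0}(P-s)\le\int_s^\infty(\cM-\cM_0),
\end{equation}
where $\cM(s)=\int_{\{\dot u>s\}}W$ and $\cM_0(s)=\frac\pi2(s_0-s)_+$. By \eqref{area} and the expansion of $\dot u$, we also have $\cM-\cM_0\to0$ as $s\to-\infty$.

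\emph{Step 3.} {\bf The sign.} We use the classical level-set argument for the torsion function. Let $s\ne0$ be a regular value less than $\max\dot u$, and let $\Sigma=\{\dot u=s\}$. One of the two sides of $\Sigma$ is relatively compact in $\Omega$. Apply Bol's inequality there to the states $S_n$ of Proposition \ref{known}. In the limit we get $(\int_\Sigma\sqrt W)^2\ge4\pi\cM(s)$. Also $\int_\Sigma|\nabla\dot u|=8\cM(s)$, since the total flux through $\partial\Omega$ is zero. By the coarea formula and Cauchy--Schwarz,
\begin{equation}\label{iso}
-\cM'(s)=\int_\Sigma\frac W{|\nabla\dot u|}\ge\frac{(\int_\Sigma\sqrt W)^2}{8\cM(s)}\ge\frac\pi2 .
\end{equation}
Thus $\cM\le\cM_0$. By \eqref{kap}, $\kappa_*>0$ unless $\cM\equiv\cM_0$.

Suppose $\cM\equiv\cM_0$. Then $s_0=\max\dot u\ge0$, and equality holds throughout \eqref{iso}. For very negative $s$, the curve $g_0(\Sigma)$ has length $\int_\Sigma\sqrt W$ and, by \eqref{area}, encloses area $\cM(s)$. So it is a circle, and $|\nabla_\zeta\dot u|$ is constant on it. Uniqueness for the Cauchy problem gives $\dot u=P\circ g_0$ near $0$.

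Near $0$, the function $\Upsilon=W^{-1}\partial_{\bar z}\dot u$ then equals $-2(g_0-\zeta_0)/g_0'$, and $|\nabla\dot u|^2=8W(s_0-\dot u)$. By real analyticity, this identity holds in $\Omega\setminus\{0\}$, and $\Upsilon$ is holomorphic in $\Omega$. If $s_0=0$, then $\Upsilon$ vanishes on $\partial\Omega$, hence everywhere, which is false. If $s_0>0$, then $\Upsilon$ is a nonzero normal vector at each boundary point. By the argument principle its number of zeros is the Euler characteristic of $\Omega$, which is at most $1$. But $\Upsilon$ vanishes both at $0$ and at a maximum point of $\dot u$, a contradiction.
\end{proof}

\section{Proof of the main results}

Let $\rho$ solve \eqref{PKS}--\eqref{data}, with barycentre $(\lambda(t),\xi(t))$. Constants may now depend on the solution. By Lemma \ref{energy}, $F$ is bounded below, so $\int I\,dt<\infty$.

We call a positive function $f$ \emph{slow} if $f(t+s)/f(t)\to1$ as $t\to\infty$, locally uniformly in $s$. If $f$ is slow, $y\ge0$ is locally bounded and $0<\theta<1$, iteration shows that
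\begin{equation}\label{slow}
y(t+T)\le\theta y(t)+Cf(t)\ \text{ for large }t\quad\Longrightarrow\quad y\ls f\ \text{ for large }t.
\end{equation}

\subsection{Concentration}
Define
\[
a(t)=\frac1{8\pi}\int\chi x\rho,\qquad r=|x-a|,\qquad M_j=\int r^j\rho,\qquad V=M_2 .
\]
Applying \eqref{ui} at $x=a$ gives $\lambda^2+|\xi-a|^2\ls V$, and hence $\int d^2\rho\ls V$.

Suppose $a$ is near $\cK$. Near $(a,a)$ we have $K_{\chi x_j}=(\partial_{x_j}+\partial_{y_j})H$. The definition of $a$ and Taylor's formula give
\begin{equation}\label{centre}
\int(x-a)\rho=O(V),\qquad a'=4\pi\nabla\gamma(a)+O(V).
\end{equation}
Put $\cD=\cL_a+4\pi\nabla\gamma(a)\cdot\partial_a$. For a family of test functions $\psi_a$ as in Lemma \ref{moment}, we obtain
\begin{equation}\label{moving}
\frac d{dt}\int\rho\psi_a=\int\rho(\cD\psi_a+4\theta)+\cQ_{\psi_a}(\rho)+O\Bigl(V\int\rho|\partial_a\psi_a|\Bigr),\qquad|\cQ_{\psi_a}(\rho)|\ls C_\psi M_1^2 .
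\end{equation}

The next lemma is qualitative, and is close to the results of \cite{S2}. We include a short proof.

\begin{lem}\label{conc}
The solution is global, and it is unbounded if $\Omega$ is of first kind. If it is unbounded, then $\lambda\to0$, $V\to0$, and every limit point of $a(t)$ is a critical point of $\gamma$.
\end{lem}

\begin{proof}
By Lemma \ref{reg}, an unbounded solution has $\liminf\lambda=0$. If the existence time were finite, \eqref{diss} would give a weak limit of $\rho(t)$, necessarily $8\pi\delta_p$ with $p\in\cK$. Take $\psi_a=\chi r^2+1-\chi$. Then $y=\int\rho\psi_a\asymp V$ tends to $0$. But \eqref{centre} and \eqref{moving} give $|y'|\ls y$, a contradiction.

Suppose $\lambda(t_n)\to\lambda_*>0$ with $t_n\to\infty$. The entropies are bounded, so a subsequence of $\rho(t_n)$ converges weakly in $L^1$ to some $\rho_*$, whose barycentre has scale $\lambda_*$. Choose $s_n\in[t_n,t_n+1]$ with $I(s_n)\to0$. By \eqref{diss}, $\rho(s_n)\rightharpoonup\rho_*$, so $\lambda(s_n)$ stays away from $0$. Then \eqref{pot} and \eqref{H1} show that $\rho_*$ is a steady state. So $\lambda$ has at most one positive limit point, by Proposition \ref{known}(a), and none if $\Omega$ is of first kind.

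The limit points of $\lambda$ form an interval. Hence $\lambda\to0$ for every unbounded solution, and then $V\to0$ by \eqref{ui}. Finally $a'\in L^2$ by \eqref{diss}, and $a'$ is bounded. So \eqref{centre} gives $\nabla\gamma(a)\to0$.
\end{proof}

From now on $\rho$ is unbounded and $t$ is large.

\subsection{Moment estimates}
Put $v=V/|\log V|$. Call a time \emph{good} if $I\le V^{-1/2}$. At good times Lemma \ref{hardy} gives
\begin{equation}\label{good}
\lambda^2\ls v,\qquad\|\rho-\sigma\|_1\ls\sqrt{IV}\to0,\qquad\|\sigma-U\|_1\to0,\qquad\int d\,\phi^2\ls I^{1/4}V^{3/4}\le V^{5/8}.
\end{equation}
The last bound is H\"older's inequality. Hence $M_1\ls\int d\,\rho\ls\lambda+V^{5/8}$ at good times. At other times $M_1^2\ls V\le V^{3/2}I$. Thus
\begin{equation}\label{M1}
M_1^2\ls\lambda^2\mathbf 1_{\rm good}+V^{5/4}+V^{3/2}I\ls v+V^{3/2}I .
\end{equation}

\begin{lem}\label{moments}
The function $V$ is slow, and $M_4(t)+\int_t^{t+1}M_3\ls v(t)$. There is $c_0>0$ such that the set $\mathcal G_t$ of good times in $[t,t+1]$ at which $\lambda^2\ge c_0v$ has measure at least $c_0$. Moreover $\Omega$ is of first kind and $|a-q|\ls V$.
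\end{lem}

\begin{proof}
\emph{Step 1.} {\bf Two positive moments.} Fix $T\ge1$. Let $p$ be a limit point of $a$ nearest to $a(t)$. Then $|a-p|=o(1)$ on $[t,t+T]$. With the functions of Lemma \ref{Lop}, put
\[
\Psi_a=\tfrac14\chi r^2(1+k_a)+\varphi^\sharp\bigl(x-\chi(x)(a-p)\bigr),\qquad\Psi_a^\flat=\varphi^\flat\bigl(x-\chi(x)(a-p)\bigr).
\]
In the variables $(y,a)$, where $y=x-a$, the operator $\cD$ is the one in \eqref{alg}, with $k=k_a$, plus $4\pi\nabla\gamma(a)\cdot\partial_a$. Comparing with the case $a=p$, we find
\[
\cD\Psi_a=-1+O(|a-p|r^3),\qquad\cD\Psi_a^\flat=-r^3+O(|a-p|r^3).
\]
Let $X=\int\rho\Psi_a$ and $Y=\int\rho\Psi_a^\flat$. Then $X\asymp V$, $X=V/4+O(M_4)$ and $Y\asymp M_4$. By \eqref{moving},
\begin{equation}\label{XY}
X'=\cQ_{\Psi_a}(\rho)+o(M_3)+O(V^{3/2}),\qquad Y'=-(1+o(1))M_3+O(M_1^2).
\end{equation}
By \eqref{M1}, the oscillation of $\log X$ on $[t,t+T]$ tends to $0$. So $V\asymp V(t)$ there for large $t$, with constants independent of $T$. As $M_3\gtrsim Y$, the second equation gives
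\[
\frac{M_4}v(t+T)\le Ce^{-T/C}\frac{M_4}v(t)+C .
\]
Taking $T$ large, we get $M_4\ls v$. The same equation then bounds $\int_t^{t+1}M_3$. Also $X\sim V/4$, so $V$ is slow.

\emph{Step 2.} {\bf Lower bound for the scale.} On $[t,t+1]$ use $\psi_a=-\frac12\chi r^4\log(r^2+V(t)^2)$, with $V(t)$ frozen. Here $\theta=0$, $C_\psi\ls|\log V|$, and
\[
\cD\psi_a=-4r^2+O\bigl(V(t)^2+r^{5/2}\bigr),\qquad|\psi_a|+|\partial_a\psi_a|\ls r^{5/2}.
\]
Since $M_{5/2}\le V^{3/4}M_4^{1/4}=o(V)$, integrating \eqref{moving} gives $\int_t^{t+1}M_1^2\gtrsim v(t)$. By \eqref{M1}, $\int_t^{t+1}\lambda^2\mathbf 1_{\rm good}\gtrsim v(t)$. As $\lambda^2\ls v$ at good times, the claim on $\mathcal G_t$ follows.

\emph{Step 3.} {\bf The concentration point.} Consider a good time. By \eqref{good} and Cauchy--Schwarz, $\int d|\rho-\sigma|=o(\sqrt v)$. Since $\sigma\ls U$, dominated convergence gives $\int d|\sigma-U|=o(\lambda)$. By \eqref{centre} it follows that $|a-\xi|=o(\sqrt v)$, and then $\int r|\rho-U_{\lambda,a}|=o(\sqrt v)$. The function $\Psi_a$ has the same means on small circles as $\varphi_1$. So Lemma \ref{moment} gives
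\[
\cQ_{\Psi_a}(\rho)=8D(p)\lambda^2+o(v).
\]
At other times $\cQ_{\Psi_a}(\rho)=O(V^{3/2}I)$.

Suppose that $D>0$ on the compact limit set of $a$. Integrating \eqref{XY} and using Step 2, we find
\[
V(t+T)-V(t)\ge\bigl(T/C-C-o(1)\bigr)v(t).
\]
For $T$ large this is positive for all large $t$, contradicting $V\to0$. So some limit point $q$ has $D(q)\le0$. By Proposition \ref{known}(b), $\Omega$ is of first kind and $q$ is a nondegenerate maximum. The limit set is connected, so $a\to q$. Finally \eqref{centre} and \eqref{slow} give $|a-q|\ls V$.
\end{proof}

\subsection{Estimates of the profile}
We may assume that coordinates were chosen with $q=0$. Put
\[
\eps=\lambda^2,\qquad L=\log(1/\eps),\qquad U_\eps=U_{\lambda,0},\qquad E=F(\rho)-F_*+32\pi^2\gamma(0).
\]

\begin{lem}\label{hell}
We have $E\ge0$, $V\sim8\pi\eps L$, $|\xi|\ls\eps L^2$ and $\|\sqrt\rho-\sqrt{U_\eps}\|_2\ls\lambda L^2$. In particular $\eps$ is slow.
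\end{lem}

\begin{proof}
The function $H\rho$ is bounded and harmonic. Two Taylor expansions at $a$ therefore give $\int\rho H\rho=64\pi^2\gamma(0)+O(V)$, that is, $E=\cE+O(V)$. Since $E$ is nonincreasing, $E\ge0$.

Consider a time in $\mathcal G_t$. Apply Lemma \ref{stab} to $\rho_1=\rho$ and $\rho_2=U|_\Omega$. As in the proof of \eqref{QU}, we can take
\[
\sigma_2=U\exp\bigl(8\pi(H(\cdot,\xi)-\gamma(\xi))+O(\lambda^2)\bigr).
\]
Then $\|\rho_2-\sigma_2\|_1\ls\lambda|\xi|+\eps L\ls V$. Hence $\|\rho-U\|_1\ls\sqrt{IV}+V$.

Let $K=C_1+I^2/\eps^2$, with $C_1$ large. On $\{\rho>KU\}$ we have $\rho^2/U\ls\phi^4/\eps$. Splitting the entropy at this level and using \eqref{H1}, we get
\[
\cH\ls\log K\Bigl(\|\rho-U\|_1+\frac{I^2}{K\eps}\Bigr)\ls(\sqrt{IV}+V)\log\Bigl(2+\frac Iv\Bigr)\ls I+V|\log V|^{1/2}.
\]
The same bound holds for $E$. Integrating it over $\mathcal G_t$ gives
\[
E(t+1)\le C\bigl(E(t)-E(t+1)\bigr)+CV|\log V|^{1/2}.
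\]
By \eqref{slow} and Lemma \ref{energy}, $E+\cH\ls V|\log V|^{1/2}$ at all large times.

Now $\|\sqrt\rho-\sqrt U\|_2^2\le\cH$. Cauchy--Schwarz and \eqref{centre} give $|\xi-a|\ls V|\log V|$. With $M_4\ls v$ they also give
\[
\Bigl|\int|x-\xi|^2(\rho-U)\Bigr|\ls\sqrt{\cH\,(v+\eps)}=o(V+\eps L).
\]
Since $\int|x-\xi|^2U\sim8\pi\eps L$, we get $V\sim8\pi\eps L$. The last estimate follows from $\|\sqrt U-\sqrt{U_\eps}\|_2\ls|\xi|/\lambda$.
\end{proof}

From now on $r=|x|$, $d=(\eps+r^2)^{1/2}$ and $\cL=\cL_0$. Apply Lemma \ref{reg} with radius a small multiple of $d(x)$. By Lemma \ref{hell}, the mass of such a ball is $O(\eps d^{-2}+\eps L^4)$. Hence $\rho\ls(1+L^4d^2)U_\eps$. Where $d\le L^{-2}$, the ratio $\rho/U_\eps$ is bounded in the scaled H\"older norm, and the mean of $|\rho/U_\eps-1|$ on the ball is $O(L^2d)$. Interpolation gives $\delta_1>0$ such that
\begin{equation}\label{inner}
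\rho\ls L^4U_\eps\ \text{ in }\Omega,\qquad|\rho/R_\eps-1|\ls(L^2d)^{\delta_1}\ \text{ for }d\le L^{-2}.
\end{equation}
Fix $\delta_0>0$, much smaller than $\delta_1$. Then
\begin{equation}\label{Aeps}
A(t)=\eps^{-1}\bigl(1+O(\eps^{\delta_0})\bigr).
\end{equation}

\begin{lem}\label{outer}
Let $\omega=L^{-n}$ with $n\ge0$, or $\omega=\eps^{\delta_0}$. Let $P_0,\dots,P_N$ be $C^1$ functions of $t$ of size $O(\eps)$, and let $P_{N+1}=0$. Suppose that
\[
P_0=\eps+O(\eps\omega),\qquad P_j'+P_{j+1}=O(\eps\omega)\quad(0\le j\le N).
\]
Then $\rho=R_\eps\bigl(1+\eps^{-1}\sum_{j=1}^NP_j\varphi_j+O(\omega)\bigr)$ uniformly in $\Omega$.
\end{lem}

\begin{proof}
For $r\le2\lambda^{1/4}$ this follows from \eqref{inner} and $\varphi_j=O(r^2)$. Let $r\ge\frac12\lambda^{1/4}$, so that $R_\eps=8\eps W(1+O(\lambda^{3/2}))$. Put $e=c-8\pi G(\cdot,0)$. Then
\[
|\nabla e(x)|\le\int|\nabla_xG(x,y)-\nabla_xG(x,0)|\,\rho(y)\,dy\ls L^4\lambda r^{-2},
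\]
as one sees from \eqref{inner} by splitting the integral where $|y|$ is a small multiple of $r$. Since $\Delta e=-\rho$ here, $|\cL e|\ls L^4\lambda^{1/4}$.

The function $w=\rho/(8W)=O(\eps L^4)$ solves
\[
w_t=\cL w-\nabla e\cdot\nabla w-w\cL e,\qquad\partial_\nu w=w\,\partial_\nu e .
\]
Hence $z=w-\sum_{j=0}^NP_j\varphi_j$ satisfies
\[
z_t-\cL z+\nabla e\cdot\nabla z=O(\eps\omega),\qquad\partial_\nu z=O(\eps\omega).
\]
Moreover $z=O(\eps\omega)$ for $\frac12\lambda^{1/4}\le r\le2\lambda^{1/4}$.

Let $\Theta_0\ge1$ be smooth, constant near $0$, with $\partial_\nu\Theta_0=1$. For $C_1$ large, $\Theta=\Theta_0+C_1\varphi_1$ is Lipschitz and $\cL\Theta\le-2$. Put $y(t)=\sup_{r\ge\lambda(t)^{1/4}}|z(\cdot,t)|$. In the region $r\ge\lambda(t)^{1/4}$, $t\le s\le t+T$, the maximum principle gives
\[
|z(\cdot,s)|\le\bigl(y(t)e^{-(s-t)/C}+C\eps(t)\omega(t)\bigr)\Theta .
\]
Take $T$ large and apply \eqref{slow} to obtain $y\ls\eps\omega$.
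\end{proof}

The choice $N=0$, $P_0=0$, $\omega=1$ gives $\rho\ls U_\eps$. From now on let $X=\int\rho\varphi_1$, so that $X\sim2\pi\eps L$. Lemma \ref{hell} gives $\int r|\rho-U_\eps|\ls\eps L^3$. By Lemma \ref{moment},
\begin{equation}\label{X}
X'=\cQ_{\varphi_1}(\rho)=8D(q)\eps+O(\lambda^3L^3).
\end{equation}
Since $e^{k_q}\varphi_1=r^2/4+O(r^4)$, direct integration gives
\begin{equation}\label{Phi}
\int R_\eps\varphi_1=\Phi(L)+O(\eps^2L),\qquad\Phi(L):=2\pi e^{-L}(L+1-\alpha).
\end{equation}

\subsection{Proof of Theorem \ref{main}(i)}
\emph{Step 1.} {\bf The formal law.} For a formal series $f_1(\Lambda)$ in $1/\Lambda$ with no constant term, set $f_0=1$ and $f_{j+1}=f_1(f_j-f_j')$. Then $f_j=O(\Lambda^{-j})$. The equation
\[
(\Lambda-\alpha)f_1+\frac4\pi\sum_{j\ge1}b_jf_{j+1}=\kappa
\]
determines the coefficients of $f_1$ one after another. They depend only on $\Omega$, and
\begin{equation}\label{f1}
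\frac\kappa{f_1}=\Lambda-\alpha+\frac\beta\Lambda+O(\Lambda^{-2}).
\end{equation}
Fix $N\ge3$. Truncate $f_1$ after the term $\Lambda^{-N-1}$, and define the $f_j$ from this truncation. The function $\Phi_N=\Phi+8e^{-\Lambda}\sum_{j=1}^Nb_jf_j$ satisfies
\begin{equation}\label{PhiN}
-f_1\Phi_N'=2\pi\kappa e^{-\Lambda}\bigl(1+O(\Lambda^{-N-1})\bigr).
\end{equation}
Define the large number $\Lambda(t)$ by $\Phi_N(\Lambda(t))=X(t)$. Since $X\sim\Phi(L)$, we have $\Lambda-L\to0$.

\emph{Step 2.} {\bf Matching.} Suppose that $\Lambda-L=O(\omega)$, where $\omega=L^{-n}$ and $0\le n\le N$. As $8D(q)=-2\pi\kappa$, formulae \eqref{X} and \eqref{PhiN} give
\begin{equation}\label{ODE}
\Lambda'=f_1(\Lambda)\bigl(1+O(\omega)\bigr).
\end{equation}
So the functions $P_j=e^{-\Lambda}f_j(\Lambda)$, $0\le j\le N$, satisfy the hypotheses of Lemma \ref{outer}.

To compute $X$, we use that lemma for $r\ge L^{-K}$ and \eqref{inner} for $r\le L^{-K}$, with $K$ large. The error from the first region is $O(\eps\omega\log L)$. The error from the second is $O(\eps L^{1+(2-K)\delta_1})=O(\eps\omega)$. By \eqref{Phi},
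\[
X=\Phi(L)+8\sum_{j=1}^Nb_jP_j+O(\eps\omega\log L).
\]
By the definition of $\Lambda$, this says that $\Phi(\Lambda)-\Phi(L)=O(\eps\omega\log L)$. Since $|\Phi'|\asymp\eps L$, we get $\Lambda-L=O(L^{-n-1/2})$. Starting from $n=0$, we reach $n=N$ in finitely many steps.

\emph{Step 3.} {\bf Integration.} Now \eqref{ODE} reads $\kappa\,dt/d\Lambda=\kappa/f_1+O(\Lambda^{1-N})$. Integrate, using \eqref{f1}. By \eqref{Aeps}, $\log A=\Lambda+O(\Lambda^{-N})$, and $\Lambda\asymp\sqrt t$. As $N$ is arbitrary, we obtain \eqref{full}; the constant $t_0$ is determined by the lowest-order case. Solving for $\log A$ gives \eqref{rate1}. Lemma \ref{outer} with $\omega=L^{-2}$ gives \eqref{prof1}. \qed

\subsection{Proof of Theorem \ref{main}(ii)}
When $D(q)=0$, the error in \eqref{X} is too large. We compare $\rho$ with the exact steady states $S_h$ instead.

\emph{Step 1.} {\bf Recentring.} For small $\tau\in\R^2$, let $\rho^\tau$ be the push-forward of $\rho$ under $\Pi(x)=x+\chi(x)\tau$. Near $(1,0)$, the continuous map
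\[
(h/\eps,\tau/\lambda)\mapsto\int(\rho^\tau-S_h)Z_{\lambda,0}
\]
differs by $O(\lambda L^2)$ from $\int_{\R^2}(U_{\lambda,\tau}-U_{\sqrt h,0})Z_{\lambda,0}$. The latter is a fixed smooth map which vanishes at $(1,0)$ and has invertible differential there. By Brouwer's theorem we can choose $(h,\tau)$ with
\[
\int(\rho^\tau-S_h)Z_{\lambda,0}=0,\qquad|h/\eps-1|+|\tau|/\lambda\ls\lambda L^2 .
\]
No regularity in $t$ is needed. In Steps 1 and 2 we consider a time with $I\le1$, and we put $J=\sqrt I+|\tau|$.

We have $(\log\rho^\tau-G\rho^\tau)\circ\Pi=\mu+\zeta$, where
\[
\zeta(x)=-\log\det\nabla\Pi(x)-\int\bigl(G(\Pi x,\Pi y)-G(x,y)\bigr)\rho(y)\,dy .
\]
The contribution of $H$ to this kernel is $O(|\tau|)$ in $C^2$. The logarithmic part vanishes when both points are near $0$, and its gradient is $O(|\tau|/|x-y|)$. Since $\rho\ls U_\eps$, it follows that
\begin{equation}\label{zeta}
\nabla\zeta(x)=\nabla\zeta(0)+O(|\tau|r),\qquad\nabla\zeta(0)=-4\pi\nabla\gamma(\tau)+O(\lambda|\tau|).
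\end{equation}
In particular $I(\rho^{s\tau})\ls J^2$ for $0\le s\le1$. Integrating $\frac d{ds}F(\rho^{s\tau})$, and changing variables in $\cA_\psi$, we find
\begin{equation}\label{shift}
F(\rho^\tau)-F(\rho)=O(|\tau|J),\qquad\cA_\psi(\rho^\tau)-\cA_\psi(\rho)=-\int\rho\nabla\zeta\cdot\nabla\psi+O(|\tau|J).
\end{equation}

Let $\sigma$ be given by Lemma \ref{hardy} for $\rho^\tau$. Since $\|\rho^\tau-U_\eps\|_1\to0$, the barycentre of $\rho^\tau$ is $(\lambda,0)+o(\lambda)$. So Lemma \ref{stab} applies with $\rho_2=\sigma_2=S_h$, and gives
\begin{equation}\label{close}
\|\rho^\tau-S_h\|_1+\|\log(\sigma/S_h)\|_{L^2(U_\eps)}\ls\sqrt VJ+\eps^2 .
\end{equation}
Take $\psi=\chi x_j$ in \eqref{shift}. We have $\cA_\psi(\rho)=O(\sqrt I)$. Since $\cA_\psi(S_h)=0$, we also have $\cA_\psi(\rho^\tau)=O(\|\rho^\tau-S_h\|_1)$. By \eqref{zeta} and the nondegeneracy of $q$, we get $|\tau|\ls\sqrt I+\eps^2+o(J)$. Thus
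\begin{equation}\label{J}
J\ls\sqrt I+\eps^2 .
\end{equation}

\emph{Step 2.} {\bf The moment and the energy.} Since $\cA_{\varphi_1}(S_h)=0$, formula \eqref{mom} gives
\[
\cQ_{\varphi_1}(S_h)=(m(h)-8\pi)(1+O(\lambda))=-2\pi\kappa_*\eps^2+O(\lambda^5L^2).
\]
By \eqref{Qlip} and \eqref{close}, $\cA_{\varphi_1}(\rho^\tau)=\cQ_{\varphi_1}(\rho^\tau)$ differs from this by $O(VJ+\lambda^5)$. Also $\int\rho\nabla\zeta\cdot\nabla\varphi_1=O(|\tau|V)$, by \eqref{zeta} and $\int x\rho=O(V)$. So \eqref{shift} and \eqref{J} yield
\begin{equation}\label{X2}
X'=-2\pi\kappa_*\eps^2+O(\lambda^5L^2+V\sqrt I+I)=-2\pi\kappa_*\eps^2+O(\lambda^5L^2+I/\lambda).
\end{equation}

Next, $\mu_h=\log S_h-GS_h$ is a constant of size $O(|\log h|)$, and $\frac d{dh}F(S_h)=(\mu_h+1)m'(h)$. From $S_h=R_h(1+O(\sqrt h))$ we see that $F(S_h)\to F_*-32\pi^2\gamma(0)$ as $h\to0$. Hence $F(S_h)=F_*-32\pi^2\gamma(0)+O(\eps^2L)$. As $G$ is a positive operator and $\rho^\tau\ls S_h$,
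\[
F(\rho^\tau)-F(S_h)\le\int\rho^\tau\log\frac{\rho^\tau}{S_h}+\mu_h\bigl(8\pi-m(h)\bigr)\le C\bigl\|\sqrt{\rho^\tau}-\sqrt{S_h}\bigr\|_2^2+C\eps^2L .
\]
By \eqref{H1} and \eqref{close}, the last norm is $O(J+\eps^2)$. With \eqref{shift} and \eqref{J} we obtain
\begin{equation}\label{E2}
E\ls I+\eps^2L .
\end{equation}
Finally, \eqref{Phi} and \eqref{close} show that
\begin{equation}\label{XPhi}
X=\Phi(L)\bigl(1+O(\lambda L^2)\bigr)
\end{equation}
at any time at which $I\ls\eps^2L$.

\emph{Step 3.} {\bf Integration.} Estimates \eqref{X2} and \eqref{E2} are trivial when $I>1$, so they hold at all large times. Since $E'=-I$, \eqref{E2} and \eqref{slow} give $E\ls\eps^2L$. Thus $\int_t^{t+1}I\ls\eps^2L$, and \eqref{XPhi} holds at some time in every unit interval.

Differentiate the relation $\int\rho Z_{\lambda,\xi}=0$ in time. Its Jacobian in $(\lambda,\xi)$, multiplied by $\lambda$, tends to an invertible matrix. So \eqref{diss} gives $|\lambda'|\ls\sqrt I$. Over a unit interval, $\lambda$ therefore changes by $O(\eps\sqrt L)$, while $X$ changes by $O(\lambda^3L^3)$ by \eqref{X}. Hence \eqref{XPhi} holds at all large times.

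Define $\Lambda(t)$ by $\Phi(\Lambda)=X$, so that $\Lambda=L+O(\lambda L^2)$. Put
\[
\Xi=e^\Lambda(\Lambda-\alpha-1),\qquad y=e^{5\Lambda/2}I .
\]
By \eqref{X2},
\[
\Xi'=-\frac{e^{2\Lambda}X'}{2\pi}=\kappa_*+O(\lambda L^2+y).
\]
On the other hand,
\[
y+\bigl(e^{5\Lambda/2}E\bigr)'=\tfrac52e^{5\Lambda/2}E\Lambda'=O(\lambda|\Xi'|)=O\bigl(\lambda(1+y)\bigr).
\]
Since $E\ge0$ and $\lambda\to0$, it follows that $\int_{t_1}^ty\ls1+\int_{t_1}^t\lambda$ for a large fixed $t_1$. Therefore
\[
\Xi(t)=\kappa_*t+O\Bigl(1+\int_{t_1}^t\lambda L^2\Bigr).
\]
This gives first $\Xi\sim\kappa_*t$, then $\eps\asymp(\log t)/t$, and finally $\Xi=\kappa_*t+O(t^{1/2}\log^{5/2}t)$. With \eqref{Aeps} we obtain \eqref{rate2}. The profile follows from Lemma \ref{outer} with $N=0$, $P_0=e^{-\Lambda}$ and $\omega=\eps^{\delta_0}$; its hypothesis on $P_0'$ holds by \eqref{X}. \qed

\subsection{Proof of Corollary \ref{disk}}
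In the unit disk, $q=0$, $k_q=0$, $W=r^{-4}$ and $\cL=\Delta-4r^{-1}\partial_r$. Thus $D(0)=-\pi$, and every solution is unbounded by Lemma \ref{conc}. We find
\[
\varphi_1=\frac{r^2}4-\frac{r^4}8,\qquad b_0=-\frac\pi8,\qquad b_1=\frac\pi{64}\int_0^1(2-s)^2\,ds=\frac{7\pi}{192}.
\]
Hence $\kappa=4$, $\alpha=5/2$ and $\beta=7/12$. The corollary follows from \eqref{rate1} and \eqref{prof1}. \qed

\end{document}
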